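\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{mthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{setup}{Setup~\thesection}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\nacc}{nacc}
\newcommand{\s}{\subseteq}
\newcommand{\sq}{\sqsubseteq}
\newcommand{\br}{\blacktriangleright}
\newcommand{\cat}{{}^\smallfrown}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ch}{\textsf{\textup{CH}}}
\newcommand{\zfc}{\textsf{\textup{ZFC}}}
\renewcommand{\restriction}{\mathbin\upharpoonright}

\title[Square and the Erd\H{o}s--Rado theorem]{Square and the sharpness of the\\ Erd\H{o}s--Rado theorem}
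\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $\theta$ is an infinite cardinal, $\kappa>\theta^+$ is regular and $\square(\kappa)$ holds,
then $\kappa\rightarrow(\kappa,\theta+2)^2$ if and only if $\nu^\theta<\kappa$ for all $\nu<\kappa$.
It follows that the relation $2^{\aleph_0}\rightarrow(2^{\aleph_0},\omega+2)^2$ at a regular continuum
has exactly the consistency strength of a weakly compact cardinal.
\end{abstract}
\maketitle

\section{Introduction}

Ramsey's theorem says that every infinite graph has an infinite independent set or an infinite clique.
Sierpi\'nski showed in 1933 that the word ``infinite'' cannot be replaced here by ``uncountable''.
Much of the theorem survives, however, if one asks less of the clique.
For a cardinal $\kappa$ and an ordinal $\tau$, the relation $\kappa\rightarrow(\kappa,\tau)^2$ asserts that
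every graph on $\kappa$ has an independent set of size $\kappa$ or a clique of order-type $\tau$.
By the Erd\H{o}s--Dushnik--Miller theorem \cite{DM}, it holds with $\tau=\omega$ for every infinite $\kappa$.
At a regular cardinal one can do better, to an extent that depends on cardinal arithmetic:

\begin{mthm}[Erd\H{o}s--Rado, \cite{ER}; see also \cite{EHMR}]\label{thm1}
Suppose that $\theta<\kappa$ are infinite regular cardinals and that $\nu^{<\theta}<\kappa$ for all $\nu<\kappa$.
Then $\kappa\rightarrow(\kappa,\theta+1)^2$.
\end{mthm}

Can the clique be lengthened by one more point, with no further help from cardinal arithmetic?
At $\aleph_1$, this is independent of $\zfc$, and large cardinals play no role.
Hajnal \cite{Haj} derived $\omega_1\nrightarrow(\omega_1,\omega+2)^2$ from $\ch$,
a hypothesis that was later reduced to $\mathfrak b=\aleph_1$ by Todor\v{c}evi\'c \cite{Tod89}
and to the stick principle by Chen, Garti and Weinert \cite{CGW}.
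On the positive side, Todor\v{c}evi\'c \cite{Tod83} forced $\omega_1\rightarrow(\omega_1,\tau)^2$ for all countable $\tau$.

Above $\aleph_1$, the two sides look different.
Laver \cite{Lav} obtained $\omega_2\nrightarrow(\omega_2,\omega+2)^2$ from Martin's axiom with $2^{\aleph_0}=\aleph_2$,
and Baumgartner \cite{Bau} forced similar failures at larger values of the continuum.
The positive results, which go back to Kunen's work on real-valued measurable cardinals, start from large cardinals:

\begin{mthm}[Todor\v{c}evi\'c, \cite{Tod86}]\label{thm2}
If there is a weakly compact cardinal, then in some forcing extension $2^{\aleph_0}$ is regular and
$2^{\aleph_0}\rightarrow(2^{\aleph_0},\tau)^2$ for all $\tau<\omega_1$.
\end{mthm}

Raghavan and Todor\v{c}evi\'c \cite{RT} returned to the question of how far Theorem~\ref{thm1} can be improved.
Write $\log_\lambda(\lambda^+)$ for the least cardinal $\theta$ with $\lambda^\theta>\lambda$.
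They asked in which circumstances $\lambda^+\rightarrow(\lambda^+,\log_\lambda(\lambda^+)+2)^2$ holds,
and they found one obstruction:

\begin{mthm}[Raghavan--Todor\v{c}evi\'c, \cite{RT}]\label{thm3}
If there is a $\lambda^+$-Souslin tree, then $\lambda^+\nrightarrow(\lambda^+,\log_\lambda(\lambda^+)+2)^2$.
\end{mthm}

Theorem~\ref{thm3} does not tell us whether the large cardinal in Theorem~\ref{thm2} is needed.
The usual constructions of Souslin trees use some form of diamond,
and a lack of large cardinals does not supply one.
What it does supply is the principle $\square(\kappa)$,
which holds at every regular uncountable $\kappa$ that is not weakly compact in $L$ \cite{Tod87}.

The method of Hajnal and Laver cannot work from $\square(\kappa)$ either.
In their graphs, any two vertices have only finitely many common neighbors below both of them.
By a theorem of Uhrik \cite{Uhr}, after adding $\aleph_2$ Cohen reals to $L$,
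every such graph on $\omega_2$ has an independent set of size $\aleph_2$.

In this paper, we construct the required graph from $\square(\kappa)$ by a different method,
and obtain a converse to the Erd\H{o}s--Rado theorem:

\begin{mainthm}
Suppose that $\theta$ is an infinite cardinal, $\kappa>\theta^+$ is regular, and $\square(\kappa)$ holds.
Then the following are equivalent:
\begin{enumerate}
\item $\kappa\rightarrow(\kappa,\theta+2)^2$;
\item $\kappa\rightarrow(\kappa,\theta^++1)^2$;
\item $\nu^\theta<\kappa$ for every cardinal $\nu<\kappa$.
\end{enumerate}
\end{mainthm}

In particular, a regular $\kappa$ with $\aleph_1<\kappa\le2^{\aleph_0}$ and $\kappa\rightarrow(\kappa,\omega+2)^2$
is weakly compact in $L$, so the hypothesis of Theorem~\ref{thm2} is optimal.
Likewise, unless $\aleph_2$ is weakly compact in $L$, the relation $\omega_2\rightarrow(\omega_2,\omega+2)^2$ is equivalent to $\ch$.
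Finally, whenever $\log_\lambda(\lambda^+)<\lambda$, the Souslin tree in Theorem~\ref{thm3} may be replaced by $\square(\lambda^+)$.

We do not treat the case $\kappa=\theta^+$.
For $\theta=\aleph_0$, the implication from (1) to (3) can fail there, by \cite{Tod83}.

\subsection{Road map}
For concreteness, suppose that $\theta=\aleph_0$ and $\kappa\le2^{\aleph_0}$.
We attach distinct reals to the ordinals below $\kappa$,
and aim for a graph in which the reals along a clique of type $\omega$ converge to the real of any vertex that lies on top of this clique.
There can then be only one such vertex.

\begin{itemize}
\item In Section~\ref{secsquare}, we fix a $\square(\kappa)$-sequence and record what we need about it.

\item Section~\ref{secdouble} contains the main idea.
We walk down from two ordinals at once, and extract from this \emph{double walk} a partial map $t$ from pairs to pairs.
On a cofinal subset of $\kappa$, we have much control over the values of $t$.
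Along a clique with a vertex on top, $t$ can behave in only two ways (Lemma~\ref{dichotomy}).

\item In Section~\ref{seccolor}, we prepare three colorings.
One of them will rule out the second of these behaviors, and the other two will together rule out the first.
This is where the gap between $\theta^+$ and $\kappa$ is exploited.

\item In Section~\ref{secmain}, we define the graph, prove the Main Theorem and draw its consequences.
\end{itemize}

\subsection{Notation and conventions}
We identify $[\kappa]^2$ with the set of ordered pairs $(\alpha,\beta)$ such that $\alpha<\beta<\kappa$.
The set of ordinals below $\kappa$ of cofinality $\chi$ is denoted by $E^\kappa_\chi$, and $\cc$ stands for $2^{\aleph_0}$.
For a set of ordinals $C$, $\acc(C)$ is the set of nonzero $\alpha\in C$ with $\sup(C\cap\alpha)=\alpha$,
and $\nacc(C):=C\setminus\acc(C)$.
By $u\sq C$ we mean that $u$ is an initial segment of $C$,
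and $u\cat y\sq C$ abbreviates ``$y\in C$ and $C\cap y=u$''.
Limit ordinals are understood to be nonzero.

\section{Square sequences and walks}\label{secsquare}

\begin{definition}[\cite{Tod87}]
For a regular uncountable cardinal $\kappa$, a \emph{$\square(\kappa)$-sequence} is a sequence $\langle C_\alpha\mid\alpha<\kappa\rangle$ such that:
\begin{enumerate}
\item $C_0=\emptyset$, $C_{\alpha+1}=\{\alpha\}$, and $C_\alpha$ is a club in $\alpha$ for every limit $\alpha$;
\item $C_\zeta=C_\alpha\cap\zeta$ whenever $\zeta\in\acc(C_\alpha)$;
\item there is no \emph{thread}, that is, no club $D\s\kappa$ with $C_\zeta=D\cap\zeta$ for all $\zeta\in\acc(D)$.
\end{enumerate}
The principle $\square(\kappa)$ asserts that such a sequence exists.
\end{definition}

The proof of the Main Theorem uses three published consequences of this principle.

\begin{fact}\label{facts}
Suppose that $\kappa\ge\aleph_2$ is regular, $\square(\kappa)$ holds, and $\theta<\kappa$ is an infinite regular cardinal.
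\begin{enumerate}
\item\label{guess} \textup{(\cite[Lemma~5.1]{RZ1}; see also the proof of \cite[Theorem~3.1]{RZ2})}
There is a $\square(\kappa)$-sequence $\langle C_\alpha\mid\alpha<\kappa\rangle$ such that, for every club $E\s\kappa$,
some limit $\delta<\kappa$ satisfies $\sup(\nacc(C_\delta)\cap E)=\delta$.
\item\label{strong} \textup{(\cite[Theorem~B]{Rin})}
There is a coloring $c:[\kappa]^2\rightarrow\theta$ that takes every value on $[Z]^2$, for every cofinal $Z\s\kappa$.
\item\label{subadd} \textup{(\cite[Theorem~3.4]{LL} with \cite[Proposition~6.5]{LH}; see also \cite[Theorem~A]{LR})}
There is a coloring $d:[\kappa]^2\rightarrow\theta$ that is unbounded on $[Z]^2$, for every cofinal $Z\s\kappa$,
and such that, for all $\alpha<\beta<\gamma<\kappa$:
\begin{align}
d(\alpha,\gamma)&\le\max\{d(\alpha,\beta),d(\beta,\gamma)\};\tag{S1}\label{S1}\\
d(\alpha,\beta)&\le\max\{d(\alpha,\gamma),d(\beta,\gamma)\}.\tag{S2}\label{S2}
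\end{align}
\end{enumerate}
\end{fact}

\begin{setup}
From here to the end of Subsection~\ref{subgraph}, we assume that:
\begin{itemize}
\item $\theta$ and $\kappa$ are infinite regular cardinals with $\theta^+<\kappa$;
\item $\square(\kappa)$ holds;
\item $\langle C_\alpha\mid\alpha<\kappa\rangle$, $c$ and $d$ are as in Fact~\ref{facts};
\item $\mathcal T:=\{C_\alpha\cap\xi\mid\alpha,\xi<\kappa\}$.
\end{itemize}
\end{setup}

Call an element of $\mathcal T$, or a finite sequence of such elements, \emph{bounded below $\zeta$}
if all the sets involved are contained in some ordinal $\eta<\zeta$.

\begin{remark}\label{few}
Every $u\in\mathcal T$ is the union of a finite set and some $C_\zeta$ with $\zeta\le\sup(u)$.
So $|\mathcal T\cap\mathcal P(\eta)|<\kappa$ for all $\eta<\kappa$.
Consequently, if a club is assigned to each finite sequence of elements of $\mathcal T$,
then club many $\zeta<\kappa$ lie in all the clubs assigned to sequences that are bounded below $\zeta$.
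\end{remark}

The next lemma is a standard part of Todor\v{c}evi\'c's oscillation theory (cf.~\cite{Tod07}).
We include a proof of the form that we need.

\begin{lemma}\label{wide}
For every stationary $Z\s\kappa$, there are $v\in\mathcal T$ and a cofinal $Y\s\kappa$ such that
$\{z\in Z\mid v\cat y\sq C_z\}$ is stationary for every $y\in Y$.
\end{lemma}
\begin{proof}
Let $Z(v,y):=\{z\in Z\mid v\cat y\sq C_z\}$, and let $Y(v)$ be the set of $y$ for which $Z(v,y)$ is stationary.
Suppose that every $Y(v)$ is bounded in $\kappa$.
By Remark~\ref{few}, there is a club $E$ of limit ordinals such that, whenever $\zeta\in E$ and $v\in\mathcal T$ is bounded below $\zeta$:
\begin{itemize}
\item $Y(v)\s\zeta$;
\item for every $y<\zeta$, if $\zeta\in Z(v,y)$, then $y\in Y(v)$.
\end{itemize}
Let $\zeta<\delta$ be elements of $Z\cap E$. Put $v:=C_\delta\cap\zeta$ and $y:=\min(C_\delta\setminus\zeta)$.
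As $\delta\in Z(v,y)$, the second bullet at $\delta$ gives $y\in Y(v)$.
As $y\ge\zeta$, the first bullet at $\zeta$ shows that $v$ is unbounded in $\zeta$. Thus $C_\zeta=C_\delta\cap\zeta$.
It follows that $\bigcup_{\delta\in Z\cap E}C_\delta$ is a thread, which is a contradiction.
\end{proof}

For $\alpha<\beta<\kappa$, the \emph{walk} from $\beta$ to $\alpha$ \cite{Tod87} is the finite decreasing sequence
that starts with $\beta_0:=\beta$, continues by $\beta_{n+1}:=\min(C_{\beta_n}\setminus\alpha)$, and ends when it reaches $\alpha$.

\begin{definition}\label{defR}
Suppose that $\delta<\beta<\kappa$ and that $\delta$ is a limit ordinal.
Let $\beta_0>\beta_1>\cdots$ be the walk from $\beta$ to $\delta$, and let $q$ be least such that $\sup(C_{\beta_q}\cap\delta)=\delta$. Put
$$R(\delta,\beta):=\langle C_{\beta_n}\cap\delta\mid n<q\rangle
\quad\text{and}\quad
\lambda_2(\delta,\beta):=\sup\bigcup_{n<q}(C_{\beta_n}\cap\delta).$$
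\end{definition}

The characteristic $\lambda_2$ comes from \cite{Rin}.

\begin{remark}\label{walks}
In the notation of Definition~\ref{defR}, $\lambda_2(\delta,\beta)<\delta$ and $C_\delta\sq C_{\beta_q}$.
Moreover, if $\lambda_2(\delta,\beta)<\alpha<\delta$, then the walk from $\beta$ to $\alpha$ begins with $\beta_0,\ldots,\beta_q$,
because $C_{\beta_n}\cap[\alpha,\delta)=\emptyset$ for all $n<q$.
\end{remark}

\section{Double walks}\label{secdouble}

A pair $(a,b)$ of distinct ordinals is \emph{forward} if $a<b$, and \emph{backward} otherwise.

\begin{definition}\label{split}
For $a,b<\kappa$, write $s(a,b)=(a',b')$ iff
$$a'\in C_a,\qquad b'\in C_b,\qquad a'\neq b',\qquad C_a\cap a'=C_b\cap b'.$$
\end{definition}

There is at most one such pair $(a',b')$.
It exists iff neither of $C_a,C_b$ is an initial segment of the other,
and then it lists the points of $C_a$ and of $C_b$ that come right after their longest common initial segment.

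\begin{definition}\label{double}
The \emph{double walk} of $(\alpha,\beta)\in[\kappa]^2$ starts with the pair $(\alpha^0,\beta^0):=(\alpha,\beta)$.
If $(\alpha^n,\beta^n)$ is forward and $s(\alpha^n,\beta^n)$ exists, then it continues with
$(\alpha^{n+1},\beta^{n+1}):=s(\alpha^n,\beta^n)$. Otherwise, it stops.
\begin{enumerate}
\item If $p$ is the least stage with $\beta^p<\alpha$, then we say that the double walk \emph{lands} at stage $p$,
and put $L(\alpha,\beta):=(\alpha^p,\beta^p)$.
\item If, in addition, stage $p+1$ exists and is backward, then we call $(\alpha,\beta)$ \emph{admissible},
and put $t(\alpha,\beta):=(\beta^{p+1},\alpha^{p+1})$.
\end{enumerate}
\end{definition}

\begin{remark}\label{merge}
A double walk is finite, and only its last pair can be backward.
For an admissible $(\alpha,\beta)$, the value $t(\alpha,\beta)\in[\kappa]^2$ is this last pair, reversed.
So if the double walks of two admissible pairs have a pair in common, then $t$ takes the same value on both.
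\end{remark}

Our first task is to show that, on a cofinal set, $L$ produces every pair from some stationary set.
Maps with properties of this kind were studied by Rinot and Zhang in \cite{RZ1}.

\begin{lemma}\label{landing}
For every cofinal $X\s\kappa$, there are a stationary $Z\s\kappa$ and cofinal subsets $X_z$ $(z\in Z)$ of $X$
such that $L(\alpha,\beta)=(z,z')$ whenever $z,z'\in Z$, $\alpha\in X_z$, $\beta\in X_{z'}$ and $z<z'<\alpha<\beta$.
\end{lemma}
\begin{proof}
For $\delta<\kappa$, let $x_\delta:=\min(X\setminus(\delta+1))$.
Let $D$ be the club of all limit $\delta<\kappa$ such that $x_\gamma<\delta$ for every $\gamma<\delta$.
For a finite sequence $R$ of elements of $\mathcal T$, for $u\in\mathcal T$ and for $z<\kappa$, put
\begin{align*}
S(R,u,z)&:=\{\delta\in D\mid R(\delta,x_\delta)=R\ \&\ u\cat z\sq C_\delta\},\\
Z(R,u)&:=\{z<\kappa\mid S(R,u,z)\text{ is stationary}\}.
\end{align*}

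\begin{claim}
For some $R$ and $u$, the set $Z(R,u)$ is stationary.
\end{claim}
\begin{proof}
Otherwise, Remark~\ref{few} yields a club $E\s D$ such that, whenever $\zeta\in E$ and $R,u$ are bounded below $\zeta$:
\begin{itemize}
\item $\zeta\notin Z(R,u)$;
\item for every $z<\zeta$, if $\zeta\in S(R,u,z)$, then $z\in Z(R,u)$.
\end{itemize}
Using Fact~\ref{facts}\eqref{guess}, fix a limit $\delta$ with $\sup(\nacc(C_\delta)\cap E)=\delta$. Then $\delta\in E$.
Pick $z\in\nacc(C_\delta)\cap E$ above $\lambda_2(\delta,x_\delta)$.
Both $R:=R(\delta,x_\delta)$ and $u:=C_\delta\cap z$ are bounded below $z$, and $\delta\in S(R,u,z)$.
The second bullet at $\delta$ gives $z\in Z(R,u)$, contrary to the first bullet at $z$.
\end{proof}

Fix such $R$ and $u$, and let $q$ be the length of $R$.
Put $Z:=Z(R,u)$ and $X_z:=\{x_\delta\mid\delta\in S(R,u,z)\}$.

Let $z<z'<\alpha<\beta$ be as in the statement.
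Write $\alpha=x_\gamma$ and $\beta=x_\delta$, where $\gamma\in S(R,u,z)$ and $\delta\in S(R,u,z')$.
By the definition of $D$, we have $\gamma<\alpha<\delta<\beta$.
Let $\alpha_0>\alpha_1>\cdots$ be the walk from $\alpha$ to $\gamma$,
and let $\beta_0>\beta_1>\cdots$ be the walk from $\beta$ to $\delta$.
For $n\le q$, we have $\alpha_n\le\alpha<\delta\le\beta_n$. For $n<q$, we have
$$C_{\alpha_n}\cap\alpha_{n+1}=C_{\alpha_n}\cap\gamma=R(n)=C_{\beta_n}\cap\delta=C_{\beta_n}\cap\beta_{n+1},$$
so that $s(\alpha_n,\beta_n)=(\alpha_{n+1},\beta_{n+1})$.
Hence the double walk of $(\alpha,\beta)$ reaches the forward pair $(\alpha_q,\beta_q)$ without having landed.
Finally, $u\cat z\sq C_\gamma\sq C_{\alpha_q}$ and $u\cat z'\sq C_\delta\sq C_{\beta_q}$, so the next pair is $(z,z')$.
Since $z'<\alpha$, this is where the double walk lands.
\end{proof}

The next lemma is the reason for requiring the backward pair to appear right after the landing.
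Its proof uses the fact that, as $\theta$ is regular,
every $\theta$-sequence of ordinals has a cofinal subsequence that is constant or strictly increasing.

\begin{lemma}[Dichotomy]\label{dichotomy}
Suppose that $\langle\alpha_i\mid i<\theta\rangle$ is a strictly increasing sequence of ordinals below some $\beta<\kappa$,
and that $(\alpha_i,\beta)$ and $(\alpha_i,\alpha_j)$ are admissible for all $i<j<\theta$.
Then, for some cofinal $I\s\theta$, one of the following holds:
\begin{enumerate}
\item $t(\alpha_i,\beta)$ is the same for all $i\in I$;
\item $t(\alpha_i,\alpha_j)=t(\alpha_i,\beta)$ for all $i<j$ in $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose not. Write $(\alpha_i^n,\beta_i^n)$ for stage $n$ of the double walk of $(\alpha_i,\beta)$.
We shall construct cofinal subsets $I_0\supseteq I_1\supseteq\cdots$ of $\theta$ and ordinals $\beta^0,\beta^1,\ldots$ such that, for every $n<\omega$:
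\begin{itemize}
\item[(a)] for every $i\in I_n$, the pair $(\alpha_i^n,\beta_i^n)$ exists, and $\beta_i^n=\beta^n$;
\item[(b)] for all $i<j$ in $I_n$, the pair $(\alpha_i^n,\alpha_j^n)$ is forward, and is stage $n$ of the double walk of $(\alpha_i,\alpha_j)$.
\end{itemize}
This will be a contradiction, since (a) implies that $\beta^{n+1}<\beta^n$ for all $n$.

Let $I_0:=\theta$ and $\beta^0:=\beta$. Now, suppose that the construction has reached $I_n$.

\begin{claim}
For every $i\in I_n$, the pair $(\alpha_i^n,\beta^n)$ is forward.
\end{claim}
\begin{proof}
Suppose that it is backward. As $(\alpha_i,\beta)$ is admissible, $n>0$ and the double walk of $(\alpha_i,\beta)$ lands at stage $n-1$.
So $\beta^{n-1}<\alpha_i$.
Pick $j\in I_n$ above $i$. The pair $(\alpha_j^{n-1},\beta^{n-1})$ is not the last one in its double walk, so it is forward. Thus
$$\alpha_j^{n-1}<\beta^{n-1}<\alpha_i.$$
By (b) for $n-1$, the double walk of $(\alpha_i,\alpha_j)$ lands no later than stage $n-1$.
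As $(\alpha_i,\alpha_j)$ is admissible, this double walk ends in a backward pair no later than stage $n$.
This contradicts (b) for $n$.
\end{proof}

The double walk of an admissible pair ends in a backward pair, so $(\alpha_i^{n+1},\beta_i^{n+1})$ exists for every $i\in I_n$.
By Definition~\ref{split},
\begin{equation}\tag{$*$}\label{agree}
C_{\alpha_i^n}\cap\alpha_i^{n+1}=C_{\beta^n}\cap\beta_i^{n+1}.
\end{equation}
Fix a cofinal $I\s I_n$ on which each of the maps $i\mapsto\alpha_i^{n+1}$ and $i\mapsto\beta_i^{n+1}$ is constant or strictly increasing.

$\br$ Suppose that $i\mapsto\beta_i^{n+1}$ is strictly increasing. Let $i<j$ be in $I$.
Then $\beta_i^{n+1}\in C_{\beta^n}\cap\beta_j^{n+1}$.
Applying \eqref{agree} to $j$ and then to $i$, we see that $\beta_i^{n+1}\in C_{\alpha_j^n}$ and that
$$C_{\alpha_j^n}\cap\beta_i^{n+1}=C_{\beta^n}\cap\beta_i^{n+1}=C_{\alpha_i^n}\cap\alpha_i^{n+1}.$$
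So $s(\alpha_i^n,\alpha_j^n)=(\alpha_i^{n+1},\beta_i^{n+1})$.
By (b), this pair belongs to the double walks of both $(\alpha_i,\alpha_j)$ and $(\alpha_i,\beta)$.
By Remark~\ref{merge}, $I$ satisfies (2), contrary to our assumption.

$\br$ Suppose that both maps are constant. By Remark~\ref{merge}, $I$ satisfies (1), again contrary to our assumption.

$\br$ In the remaining case, $i\mapsto\beta_i^{n+1}$ has a constant value $\beta^{n+1}$, and $i\mapsto\alpha_i^{n+1}$ is strictly increasing.
The right-hand side of \eqref{agree} is now independent of $i\in I$.
So, for all $i<j$ in $I$, $s(\alpha_i^n,\alpha_j^n)$ is the forward pair $(\alpha_i^{n+1},\alpha_j^{n+1})$.
Thus $I_{n+1}:=I$ satisfies (a) and (b).
\end{proof}

\section{Three colorings}\label{seccolor}

The first coloring attains each of its values on a large rectangle.

\begin{lemma}\label{label}
There is a coloring $\ell:[\kappa]^2\rightarrow\theta$ such that, for every cofinal $Y\s\kappa$ and every $k<\theta$,
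there are cofinal $A,B\s Y$ with $\ell(a,b)=k$ for all $a\in A$ and $b\in B$ such that $a<b$.
\end{lemma}
\begin{proof}
Let $\ell(a,b):=c(L(a,b))$ if $L(a,b)$ exists and is forward, and $\ell(a,b):=0$ otherwise.
Given $Y$ and $k$, apply Lemma~\ref{landing} to $Y$, obtaining $Z$ and $\langle Y_z\mid z\in Z\rangle$.
Pick $z<z'$ in $Z$ with $c(z,z')=k$. Then $A:=Y_z\setminus(z'+1)$ and $B:=Y_{z'}$ are as required.
\end{proof}

The second coloring is unbounded on a small piece of any large rectangle, and remains so when this piece is thinned out.
We obtain it by reading labels along walks, a technique of Shelah \cite{She} that Rinot \cite{Rin} adapted to $\square(\kappa)$-sequences.

\begin{lemma}\label{bound}
There is a coloring $m:[\kappa]^2\rightarrow\theta$ such that, for all cofinal $A,B\s\kappa$,
there are $a_j\in A$ and $b_j\in B$ $(j<\theta^+)$ satisfying:
\begin{enumerate}
\item $a_j<b_i$ for all $i,j<\theta^+$;
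\item for every cofinal $J\s\theta^+$ and every $\varepsilon<\theta$, there are $i,j\in J$ with $m(a_j,b_i)\ge\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{wide} to the stationary set $E^\kappa_{\theta^+}$, obtaining $v$ and $Y$.
Choose distinct $y_j\in Y$ for $j<\theta^+$, and let $H_j:=\{\xi<\kappa\mid v\cat y_j\sq C_\xi\}$.
These sets are pairwise disjoint, and each $S_j:=H_j\cap E^\kappa_{\theta^+}$ is stationary.

For $a<b<\kappa$, let $w(a,b)$ be the finite set of all $j<\theta^+$ such that the walk from $b$ to $a$ meets $H_j$.
If $\delta\in H_j$ and $C_\delta\sq C_\xi$, then $\xi\in H_j$. So, by Remark~\ref{walks},
\begin{equation}\tag{$**$}\label{seen}
\text{if }\delta\in S_j\text{ and }\lambda_2(\delta,b)<a<\delta<b,\text{ then }j\in w(a,b).
\end{equation}
Fix an injection $e_j:j\rightarrow\theta$ for each $j<\theta^+$, and let
$$m(a,b):=\max(\{0\}\cup\{e_j(i)\mid i,j\in w(a,b)\ \&\ i<j\}).$$

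Let $A,B\s\kappa$ be cofinal. For $\zeta<\kappa$, write $b(\zeta):=\min(B\setminus(\zeta+1))$.
For each $i<\theta^+$, Fodor's lemma gives a stationary $S_i'\s S_i$ on which $\zeta\mapsto\lambda_2(\zeta,b(\zeta))$ has a constant value $\eta_i$.
Let $\eta:=\sup_{i<\theta^+}\eta_i$, so that $\eta<\kappa$. We make the following choices, in this order:
\begin{itemize}
\item for each $j<\theta^+$, pick $\xi_j\in S_j$ above $\eta$ with $\sup(A\cap\xi_j)=\xi_j$;
\item for each $i<\theta^+$, pick $\zeta_i\in S_i'$ above all the $\xi_j$'s, and let $b_i:=b(\zeta_i)$;
\item for each $j<\theta^+$, pick $a_j\in A\cap\xi_j$ above $\eta$ and above $\lambda_2(\xi_j,b_i)$ for all $i<j$.
\end{itemize}
The last choice is possible because $\cf(\xi_j)=\theta^+$. Clause~(1) is clear.

Let $i<j<\theta^+$. Applying \eqref{seen} with $\delta=\zeta_i$ and with $\delta=\xi_j$, we get $i,j\in w(a_j,b_i)$.
Hence $m(a_j,b_i)\ge e_j(i)$.
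Now, given $J$ and $\varepsilon$ as in Clause~(2), take $j\in J$ with $|J\cap j|=\theta$.
As $e_j$ is injective, some $i\in J\cap j$ satisfies $e_j(i)\ge\varepsilon$.
\end{proof}

The third coloring is $d$. We need the following simple property of it.

\begin{lemma}\label{fiber}
Let $Q\s\kappa$ be cofinal. For every large enough $\gamma<\kappa$ and every $k<\theta$,
there are cofinally many $\beta\in Q$ with $d(\gamma,\beta)>k$.
\end{lemma}
\begin{proof}
Otherwise, there are $k<\theta$ and a cofinal $\Gamma\s\kappa$ such that, for each $\gamma\in\Gamma$,
$d(\gamma,\beta)\le k$ for all large enough $\beta\in Q$.
Given $\gamma<\gamma'$ in $\Gamma$, take $\beta\in Q$ that is large enough for both. By \eqref{S2}, $d(\gamma,\gamma')\le k$.
So $d$ is bounded on $[\Gamma]^2$, contradicting Fact~\ref{facts}\eqref{subadd}.
\end{proof}

\section{A proof of the Main Theorem}\label{secmain}

\subsection{The graph}\label{subgraph}
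Edges will be subject to three requirements, each of which has a precedent.
The first is Sierpi\'nski's.
The second matches a label with the place where two functions split, in the spirit of the proof of Theorem~\ref{thm3}.
The third bounds the distance between neighbors, in the spirit of the construction from $\mathfrak b=\aleph_1$ in \cite{Tod89}.

\begin{theorem}\label{graph}
Under Setup~\ref{secsquare}, suppose that $\nu$ is a cardinal with $\nu^{<\theta}<\kappa\le\nu^\theta$.
Then $\kappa\nrightarrow(\kappa,\theta+2)^2$.
\end{theorem}
\begin{proof}
Fix pairwise distinct functions $f_\alpha:\theta\rightarrow\nu$ for $\alpha<\kappa$.
For $\alpha<\beta$, let $\Delta(\alpha,\beta)$ be the least $k$ with $f_\alpha(k)\neq f_\beta(k)$.
Let $G$ be the graph on $\kappa$ whose edges are the admissible pairs $(\alpha,\beta)\in[\kappa]^2$ that satisfy all of the following:
\begin{itemize}
\item[(E1)] $f_\beta$ is lexicographically smaller than $f_\alpha$;
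\item[(E2)] $\ell(t(\alpha,\beta))=\Delta(\alpha,\beta)$;
\item[(E3)] $\Delta(\alpha,\beta)\le d(\alpha,\beta)\le m(t(\alpha,\beta))$.
\end{itemize}

\begin{claim}
$G$ has no clique of order-type $\theta+2$.
\end{claim}
\begin{proof}
Suppose that $\langle\alpha_i\mid i<\theta+2\rangle$ is the increasing enumeration of a clique.
By (E1), $\langle f_{\alpha_i}\mid i<\theta\rangle$ is lexicographically decreasing.
It follows by induction on $k<\theta$ that $\langle f_{\alpha_i}\restriction k\mid i<\theta\rangle$ is eventually constant.
Indeed, at a successor step the values at the new coordinate are eventually non-increasing,
and at a limit step we use the regularity of $\theta$.
Let $g:\theta\rightarrow\nu$ be the union of these eventual values.

Choose $\beta\in\{\alpha_\theta,\alpha_{\theta+1}\}$ with $f_\beta\neq g$, and let $k$ be least with $f_\beta(k)\neq g(k)$.
After discarding fewer than $\theta$ initial points and reindexing,
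we may assume that $f_{\alpha_i}\restriction(k+1)=g\restriction(k+1)$ for all $i<\theta$.
Then $\Delta(\alpha_i,\beta)=k<\Delta(\alpha_i,\alpha_j)$ for all $i<j<\theta$.
Let $I\s\theta$ be given by Lemma~\ref{dichotomy}.

$\br$ Suppose that $t(\alpha_i,\beta)$ is the same for all $i\in I$, and let $\varepsilon$ be the value of $m$ at this pair.
By (E3) and \eqref{S2}, for all $i<j$ in $I$,
$$\Delta(\alpha_i,\alpha_j)\le d(\alpha_i,\alpha_j)\le\max\{d(\alpha_i,\beta),d(\alpha_j,\beta)\}\le\varepsilon.$$
This is impossible, since $f_{\alpha_i}\restriction(\varepsilon+1)$ is eventually constant.

$\br$ Otherwise, $t(\alpha_i,\alpha_j)=t(\alpha_i,\beta)$ for all $i<j$ in $I$.
Then (E2) gives $\Delta(\alpha_i,\alpha_j)=\Delta(\alpha_i,\beta)=k$, which is again impossible.
\end{proof}

\begin{claim}
Every cofinal $X\s\kappa$ contains an edge of $G$.
\end{claim}
\begin{proof}
Apply Lemma~\ref{landing} to $X$, obtaining $Z$ and $\langle X_z\mid z\in Z\rangle$.
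For $\sigma\in{}^{<\theta}\nu$, write $X_z[\sigma]:=\{\alpha\in X_z\mid\sigma\s f_\alpha\}$.

Let $z\in Z$. Since $|{}^{<\theta}\nu|<\kappa$, the union of those sets $X_z[\sigma]$ that are bounded in $\kappa$ is itself bounded.
Considering two elements of $X_z$ outside of this union, we find $k<\theta$ and $\sigma,\sigma'\in{}^{k+1}\nu$ such that:
\begin{itemize}
\item $\sigma\restriction k=\sigma'\restriction k$ and $\sigma'(k)<\sigma(k)$;
\item $X_z[\sigma]$ and $X_z[\sigma']$ are cofinal in $\kappa$.
\end{itemize}
Passing to a stationary subset of $Z$, we may assume that $k$, $\sigma$ and $\sigma'$ do not depend on $z$.

Next, apply Lemma~\ref{wide} to $Z$, obtaining $v$ and $Y$.
Apply Lemma~\ref{label} to $Y$ and $k$, obtaining $A,B\s Y$.
Apply Lemma~\ref{bound} to $A$ and $B$, obtaining $\langle(a_j,b_j)\mid j<\theta^+\rangle$.
Using that $\kappa$ is regular and greater than $\theta^+$, make the following choices below $\kappa$, in this order:
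\begin{enumerate}
\item for each $i<\theta^+$, some $z_i\in Z$ with $v\cat b_i\sq C_{z_i}$;
\item for each $j<\theta^+$, some $z_j'\in Z$ above all the $z_i$'s, with $v\cat a_j\sq C_{z_j'}$;
\item an ordinal $\gamma$ above all the $z_j'$'s, which is large enough in the sense of Lemma~\ref{fiber} for each of the sets $X_{z_j'}[\sigma']$;
\item for each $i<\theta^+$, some $\alpha_i\in X_{z_i}[\sigma]$ above $\gamma$;
\item an ordinal $\delta$ above all the $\alpha_i$'s;
\item for each $j<\theta^+$, some $\beta_j\in X_{z_j'}[\sigma']$ above $\delta$, with $d(\gamma,\beta_j)>\max\{k,d(\gamma,\alpha_j)\}$.
\end{enumerate}

Let $i,j<\theta^+$. As $z_i<z_j'<\alpha_i<\beta_j$, we have $L(\alpha_i,\beta_j)=(z_i,z_j')$.
This pair is forward, and $s(z_i,z_j')$ is the backward pair $(b_i,a_j)$.
So $(\alpha_i,\beta_j)$ is admissible, and
$$t(\alpha_i,\beta_j)=(a_j,b_i).$$
Since $\sigma\s f_{\alpha_i}$ and $\sigma'\s f_{\beta_j}$, requirement (E1) holds and $\Delta(\alpha_i,\beta_j)=k$.
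Since $a_j\in A$, $b_i\in B$ and $a_j<b_i$, we have $\ell(a_j,b_i)=k$, so (E2) holds as well.

It remains to find $i$ and $j$ for which (E3) holds.
Fix a cofinal $J\s\theta^+$ and $\varepsilon_0,\varepsilon_1<\theta$ such that, for all $j\in J$,
$$d(\gamma,\alpha_j)=\varepsilon_0\quad\text{and}\quad\max\{d(\alpha_j,\delta),d(\delta,\beta_j)\}=\varepsilon_1.$$
By Lemma~\ref{bound}(2), there are $i,j\in J$ with $m(a_j,b_i)\ge\varepsilon_1$.
Applying \eqref{S1} to $\gamma<\alpha_i<\beta_j$ gives
$$\max\{k,\varepsilon_0\}<d(\gamma,\beta_j)\le\max\{\varepsilon_0,d(\alpha_i,\beta_j)\},$$
and hence $k<d(\alpha_i,\beta_j)$.
Applying \eqref{S1} to $\alpha_i<\delta<\beta_j$ gives $d(\alpha_i,\beta_j)\le\varepsilon_1\le m(a_j,b_i)$.
So $(\alpha_i,\beta_j)$ is an edge.
\end{proof}

By the two claims, $G$ witnesses $\kappa\nrightarrow(\kappa,\theta+2)^2$.
\end{proof}

\subsection{The converse and its consequences}
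We now drop Setup~\ref{secsquare}. In particular, $\theta$ need not be regular.

\begin{proof}[Proof of the Main Theorem]
That (3) implies (2) is Theorem~\ref{thm1} applied to $\theta^+$, and (2) trivially implies (1).

Suppose that (3) fails. Let $\chi\le\theta$ be the least cardinal such that $\nu^\chi\ge\kappa$ for some cardinal $\nu<\kappa$, and fix such a $\nu$.
Clearly, $\chi$ is infinite. By the minimality of $\chi$ and the regularity of $\kappa$, we have $\nu^{<\chi}<\kappa$.
If $\chi$ were singular, then minimality would give $\nu^\chi\le(\nu^{<\chi})^{\cf(\chi)}<\kappa$. So $\chi$ is regular.
As $\chi^+<\kappa$, Theorem~\ref{graph} yields $\kappa\nrightarrow(\kappa,\chi+2)^2$, and so (1) fails.
\end{proof}

In the next two corollaries, we use Todor\v{c}evi\'c's theorem \cite{Tod87} that
a regular uncountable cardinal $\kappa$ at which $\square(\kappa)$ fails is weakly compact in $L$.

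\begin{cor}
Let $\theta$ be an infinite cardinal such that $\theta^{++}$ is not weakly compact in $L$.
Then $2^\theta=\theta^+$ iff $\theta^{++}\rightarrow(\theta^{++},\theta+2)^2$.
\end{cor}
\begin{proof}
Apply the Main Theorem with $\kappa:=\theta^{++}$, noting that $(\theta^+)^\theta=2^\theta$.
\end{proof}

\begin{cor}\label{lower}
Each of the following implies that $\kappa$ is weakly compact in $L$:
\begin{enumerate}
\item $\kappa$ is regular, $\aleph_1<\kappa\le\cc$, and $\kappa\rightarrow(\kappa,\omega+2)^2$;
\item $\kappa=\lambda^+$ for an infinite cardinal $\lambda$ with $\log_\lambda(\lambda^+)<\lambda$, and $\kappa\rightarrow(\kappa,\log_\lambda(\lambda^+)+2)^2$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\theta$ be $\aleph_0$ in the first case, and $\log_\lambda(\lambda^+)$ in the second.
Then $\theta^+<\kappa$, Clause~(1) of the Main Theorem holds, and its Clause~(3) fails. So $\square(\kappa)$ fails.
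\end{proof}

\begin{cor}\label{equi}
The following are equiconsistent over $\zfc$:
\begin{enumerate}
\item there is a weakly compact cardinal;
\item $\cc$ is regular and $\cc\rightarrow(\cc,\tau)^2$ for all $\tau<\omega_1$;
\item $\cc$ is regular and $\cc\rightarrow(\cc,\omega+2)^2$;
\item $\cf(\cc)>\aleph_1$ and $\cc\rightarrow(\cc,\omega+2)^2$.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem~\ref{thm2} leads from (1) to (2), and (2) implies (3).
By Hajnal's theorem \cite{Haj}, (3) refutes $\ch$, and hence implies (4).

Assume (4), and let $\kappa:=\cf(\cc)$. By Corollary~\ref{lower}(1), it suffices to verify that $\kappa\rightarrow(\kappa,\omega+2)^2$.
Fix a non-decreasing surjection $\pi:\cc\rightarrow\kappa$.
Given a graph $G$ on $\kappa$, join $\alpha<\beta<\cc$ iff $\pi(\alpha)<\pi(\beta)$ and $(\pi(\alpha),\pi(\beta))$ is an edge of $G$.
Then $\pi$ maps every independent set of size $\cc$ onto a cofinal $G$-independent set,
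and maps every clique onto a $G$-clique of the same order-type.
\end{proof}

\begin{remark}
Corollary~\ref{equi} does not cover the case in which $\cc$ is singular of cofinality $\aleph_1$.
\end{remark}

\end{document}
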